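# Global existence and scattering for two-dimensional quasilinear Klein–Gordon equations without decay assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that quadratic quasilinear Klein–Gordon equations on $\mathbb R^{1+2}$ have global solutions for all small data in $H^{s+1}\times H^s$, $s>7$, and that these solutions scatter in the same space. No weight, null condition or conservation law is assumed. This improves the almost global lifespan $e^{c/\varepsilon^2}$ of Hou and Yin. The result extends to systems with several masses and to fully nonlinear equations.

## 1. Introduction

For $u=(u^1,\dots,u^n):\mathbb R\times\mathbb R^2\to\mathbb R^n$ consider
$$g^{\alpha\beta}(u,\partial u)\,\partial_\alpha\partial_\beta u^A+m_A^2u^A=f^A(u,\partial u),\qquad A=1,\dots,n.\tag{1.1}$$
Here $\partial=(\partial_t,\nabla)$, and repeated Greek indices are summed over $0,1,2$. The functions $g^{\alpha\beta}=g^{\beta\alpha}$ and $f^A$ are real and smooth near $0$. We assume that $g(0)=g_0:=\operatorname{diag}(1,-1,-1)$, that $f$ vanishes to second order at $0$, and that
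$$0<\max_A m_A<2\min_A m_A.\tag{1.2}$$
The case $n=1$ contains every equation $\Box u+u=F(u,\partial u,\partial^2u)$ with $F$ smooth, at least quadratic, and linear in $\partial^2u$. Write $u[t]=(u(t),\partial_tu(t))$ and $\mathcal H^s=H^{s+1}\times H^s$.

### Previous results

For small *localized* data in two dimensions, global existence is due to Simon–Taflin [16] and Ozawa–Tsutaya–Tsutsumi [13]. For data that are only assumed to have size $\varepsilon$ in a Sobolev space, the following is known.

* Delort and Fang [1] obtained the lifespan $\exp(c\varepsilon^{-2/3})$ in two dimensions, for semilinear equations with a null condition.
* Schottdorf [14] proved global existence and scattering for quadratic nonlinearities that contain no derivatives, including systems with nonresonant masses.
* Hou and Yin [4] treated the general scalar quasilinear equation. They proved global existence in dimensions at least three. In dimension two they obtained the lifespan $\exp(c\varepsilon^{-2})$ in $\mathcal H^N$, $N\ge11$. They obtained global existence, with scattering in $\mathcal H^0$, if $N\ge12$ and a norm with weight $\langle x\rangle^\alpha$, $\alpha>0$, is also small.

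To my knowledge, [4] is the best previous result for (1.1) with unweighted data. Among more recent works, Huang–Ifrim–Tataru [5] treat one dimension, and Xu–Zhou [18] treat compactly supported data in three dimensions.

Ifrim and Tataru [8] conjectured that cubic quasilinear dispersive flows in two or more dimensions have global scattering solutions for small nonlocalized data. They proved this for Schrödinger flows, and with Pineau [7] for gravity water waves. Those results do not cover (1.1).

### New results

**Theorem 1.** *Let $s>7$. There are $\varepsilon_0,C>0$ such that, if $\|u[0]\|_{\mathcal H^s}\le\varepsilon_0$, then (1.1) has a unique global solution with $u[\cdot]\in C(\mathbb R;\mathcal H^s)$. It satisfies*
$$\sup_{t\in\mathbb R}\|u[t]\|_{\mathcal H^s}\le C\|u[0]\|_{\mathcal H^s}.$$
*Moreover, there are solutions $u_\pm$ of $(\Box+m_A^2)u_\pm^A=0$ such that*
$$\lim_{t\to\pm\infty}\|u[t]-u_\pm[t]\|_{\mathcal H^s}=0.$$

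**Corollary 2.** *Let $s>8$.*

*(a) Theorem 1 also holds for the scalar fully nonlinear equation $\Box u+u=F(u,\partial u,\nabla\partial u)$, for any smooth $F$ vanishing to second order at $0$.*

*(b) Any two solutions $u,u'$ of (1.1) with sufficiently small data in $\mathcal H^s$ satisfy*
$$\|u[t]-u'[t]\|_{\mathcal H^{s-1}}\approx\|u[0]-u'[0]\|_{\mathcal H^{s-1}}\quad\text{uniformly in }t\in\mathbb R.$$
*In particular, a small solution is determined by its scattering state.*

Theorem 1 makes the two-dimensional lifespan in [4, Theorem 1.1] infinite and removes the weight from [4, Theorem 1.2]. It also needs fewer derivatives and gives scattering in the top norm. It settles the last open dimension, since in one dimension arbitrarily small data can blow up [10]. I do not claim that the condition $s>7$ is optimal.

### Method

After a normal form, the energy estimate at high frequency requires a bound for $\iint|u_{\rm low}|^2|u_{\rm high}|^2$. In [4] this is obtained from the $L^2_tL^\infty_x$ Strichartz estimate, which loses a logarithm of time.

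We instead regard $|u_{\rm high}|^2dx\,dt$ as a measure and apply Schur's test to the free low-frequency propagator. Its kernel is $O(1/t)$ in a cone strictly inside the light cone, and decays faster outside that cone. A Morawetz estimate shows that high-frequency energy leaves every such cone, so the integral against $1/t$ converges.

Several ideas are borrowed. Normal forms are due to Shatah [15], modified energies to Hunter–Ifrim–Tataru–Wong [6], and frequency envelopes to Tao [17]. Bootstrapping translation-invariant bilinear $L^2$ bounds follows Ifrim–Tataru [8], who prove such bounds by interaction Morawetz identities. Our convex multiplier is a variant of Nakanishi's [11], and is related to the propagation estimates of Graf [2].

## 2. Setup and the bootstrap

### Notation

The letters $\lambda,\mu,\nu$ denote numbers in $\{1,2,4,\dots\}$. Fix a smooth radial $\varphi$ with $0\le\varphi\le1$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Let $P_{\le\lambda}=\varphi(D/\lambda)$, and put $P_{\le\lambda}=0$ if $\lambda<1$. Let $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$. We write $v_\lambda=P_\lambda v$, $v_{\le\lambda}=P_{\le\lambda}v$ and $\tau_yv(x)=v(x-y)$.

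A *$\lambda$-multiplier* is a Fourier multiplier $Z$ whose symbol satisfies $|\nabla^NZ(\xi)|\lesssim_N\lambda^{-N}$ for all $N\ge0$ and is supported in $\lambda/4\le|\xi|\le4\lambda$ (in $|\xi|\le4$ if $\lambda=1$). Its kernel $\check Z$ satisfies
$$\int(1+\lambda|y|)\,|\check Z(y)|\,dy\lesssim1.\tag{2.1}$$
Fix $\lambda$-multipliers $\tilde P_\lambda$ with real radial symbols $\tilde\varphi_\lambda$ such that $\tilde P_\lambda P_\lambda=P_\lambda$.

Dividing (1.1) by $g^{00}$ and changing $f$, we may assume that
$$g=g_0+h,\qquad h^{00}=0.$$
The letters $j,k,l$ denote labels $(A,\pm)$. For $l=(A,\pm)$ put $m_l=m_A$ and
$$\omega_l(\xi)=\pm\sqrt{m_A^2+|\xi|^2},\qquad U^l=(\partial_t+i\omega_l(D))u^A,\qquad \mathcal N^l=f^A-h^{\alpha\beta}\partial_\alpha\partial_\beta u^A.$$
With $U=(U^l)_l$ we have $\|U(t)\|_{H^s}\approx\|u[t]\|_{\mathcal H^s}$, and
$$(\partial_t-i\omega_l(D))U^l=\mathcal N^l.\tag{2.2}$$

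Let $\mathbf u^{(r)}$ be the vector consisting of $(u,\partial u)$ and its spatial derivatives of order at most $r$. Each component of $\mathbf u^{(r)}$ has the form $\sum_jb_j(D)U^j$ with smooth symbols $b_j$ of order $r$.

Let $\mathcal O^r_d$ be the class of smooth functions of $\mathbf u^{(r)}$ that vanish to order $d$ at $0$. Since $h^{00}=0$, we have $\mathcal N\in\mathcal O^1_2$. Using the equation to eliminate $\partial_t^2u$, we see that every $\partial_\alpha$ maps $\mathcal O^r_d$ to $\mathcal O^{r+1}_d$.

### Standard facts

**Local theory** (see [9] and [3, §6.4]). Call a solution *smooth* if it is $C^\infty$ in time with values in $H^\infty=\bigcap_NH^N$. Let $s>2$. Data in $H^\infty$ that are small in $\mathcal H^s$ give a unique smooth local solution. It depends smoothly on parameters in the data, and it continues as long as its $\mathcal H^s$ norm stays below a fixed small constant. Two small $\mathcal H^s$ solutions satisfy
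$$\|u[t]-u'[t]\|_{\mathcal H^0}\le Ce^{C|t|}\|u[0]-u'[0]\|_{\mathcal H^0}.\tag{2.3}$$
Local existence and continuation also hold for the equation in Corollary 2(a) when $s>3$.

**Dispersion** (see [12, Corollaries 2.36, 2.38] or [4, Lemma 2.1]). The kernel $K_\mu(t,x)$ of $e^{it\omega_j(D)}\tilde P_\mu^2$ satisfies
$$|K_\mu(t,x)|\lesssim\mu^2\langle t\rangle^{-1}.\tag{2.4}$$
The usual $TT^*$ argument gives the non-endpoint Strichartz estimates
$$\|e^{it\omega_j(D)}\tilde P_\mu\phi\|_{L^p_tL^q_x}\lesssim\mu^{2/p}\|\phi\|_2,\qquad \tfrac1p+\tfrac1q=\tfrac12,\quad p>2.\tag{2.5}$$

### The bootstrap proposition

Since $s>7$, we can fix exponents with
$$2<p<3,\qquad\sigma>4,\qquad\sigma+p+1<s,\qquad \tfrac1p+\tfrac1q=\tfrac12.\tag{2.6}$$
Let $(a_\lambda)$ be positive numbers satisfying
$$a_\lambda\le\varepsilon\lambda^{-s},\qquad(\lambda/\nu)^{s+1}\le a_\nu/a_\lambda\le(\lambda/\nu)^{s-1}\quad\text{for }\lambda\le\nu.\tag{2.7}$$
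We will often use the consequence
$$\sum_\nu\min(1,\nu/\lambda)^N\nu^\kappa a_\nu\lesssim\lambda^\kappa a_\lambda\qquad(0\le\kappa\le6,\ N>s+1).\tag{2.8}$$

Space-time norms are taken over $[0,T]\times\mathbb R^2$. We write $L^2$ for $L^2_{t,x}$ and $\|\cdot\|_r$ for the spatial $L^r$ norm.

**Proposition 3.** *There is $C_0$ such that the following holds for all sufficiently small $\theta>0$ and all $0<\varepsilon\le\theta^2$. Assume (2.7). Let $u$ be a smooth solution on $[0,T]$ with $\|U_\lambda(0)\|_2\le\theta a_\lambda$. Suppose that, for all $\lambda,\mu,y$,*
$$\|U_\lambda\|_{L^\infty L^2}\le a_\lambda,\tag{B1}$$
$$\|U_\lambda\|_{L^pL^q}\le\lambda^2a_\lambda,\tag{B2}$$
$$\big\||U_\lambda|\,|\tau_yU_\mu|\big\|_{L^2}\le\varepsilon\mu^{-\sigma}a_\lambda.\tag{B3}$$
*Then (B1)–(B3) hold with their right sides multiplied by $C_0\theta$.*

Sections 3–7 prove this proposition. Its hypotheses are in force there, and implicit constants are independent of $T,\theta,\varepsilon,(a_\lambda)$ and $u$. Since $u$ is smooth, all dyadic series below converge and may be differentiated term by term.

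## 3. Norms and multilinear estimates

### Norms adapted to the solution

Define
$$\|v\|_X=\|v\|_{L^\infty L^2}+\varepsilon^{-1}\sup_{\mu,y}\mu^\sigma\big\||v|\,|\tau_yU_\mu|\big\|_{L^2},$$
$$\|F\|_M=\|F\|_{L^\infty}+\sup_{\|v\|_X\le1}\|Fv\|_{L^2},$$
$$\|F\|_{M_2}=\sup_{\|v\|_X\le1}\|Fv^2\|_{L^1},\qquad\|F\|_Y=\sup_{\|v\|_X\le1}\|Fv\|_{L^1}.$$
These four norms are substitutes for $L^\infty L^2$, $L^\infty\cap L^2L^\infty$, $L^1L^\infty$ and $L^1L^2$, respectively. The definitions and Cauchy–Schwarz give
$$\begin{aligned}\|Fv\|_{X\cap L^2}&\le\|F\|_M\|v\|_X,&\|Fv\|_Y&\le\|F\|_M\|v\|_{L^2},\\ \|FF'\|_{M_2}&\le\|F\|_M\|F'\|_M,&\|Fv\|_Y&\le\|F\|_{M_2}\|v\|_X.\end{aligned}\tag{3.1}$$
By (B1), (B3) and Bernstein's inequality,
$$\|U_\lambda\|_X\le2a_\lambda,\qquad\|U_\mu\|_M\lesssim\varepsilon\mu^{-\sigma},\qquad\|\mathbf u^{(2)}\|_M\lesssim\varepsilon.\tag{3.2}$$

Call a norm *admissible* if it is monotone in $|v|$, is invariant under spatial translations, and satisfies Minkowski's integral inequality. The four norms above are admissible, as are mixed Lebesgue norms. Convolution with an integrable spatial kernel is bounded in every admissible norm.

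**Lemma 4.** *Let $d\ge1$, and let $E,E',E''$ be admissible norms such that*
$$\|F_1\cdots F_{d-1}v\|_{E''}\le\|F_1\|_{E'}\cdots\|F_{d-1}\|_{E'}\|v\|_E.$$
*If $G\in\mathcal O^r_d$ and $r\le2$, then for every integer $N\geq 0$,*
$$\|G_\lambda\|_{E''}\lesssim_N\|\mathbf u^{(r)}\|_{E'}^{d-1}\sum_\nu\min(1,\nu/\lambda)^N\nu^r\|U_\nu\|_E.$$
*The same holds for spatial norms at a fixed time.*

*Proof.* Write $\mathbf v=\mathbf u^{(r)}$ and $G=G(\mathbf v)$. We use Meyer's telescoping decomposition
$$G(\mathbf v)=\sum_\nu\mathfrak m_\nu\mathbf v_\nu,\qquad\mathfrak m_\nu=\int_0^1G'(\mathbf v_{\le\nu/2}+\varsigma\mathbf v_\nu)\,d\varsigma.$$
Put $\ell_\nu=\sum_{e=0}^N\nu^{-e}(|\nabla^e\mathbf v_{\le\nu}|+|\nabla^e\mathbf v_{\le\nu/2}|)$. Then $\|\ell_\nu\|_{L^\infty}\lesssim\varepsilon$ and $\|\ell_\nu\|_{E'}\lesssim\|\mathbf v\|_{E'}$.

Since $G'$ vanishes to order $d-1$, the chain rule gives $|\nabla^e\mathfrak m_\nu|\lesssim\nu^e\ell_\nu^{d-1}$ for $e\le N$. Hence
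$$\|\nabla^e(\mathfrak m_\nu\mathbf v_\nu)\|_{E''}\lesssim\nu^e\|\mathbf v\|_{E'}^{d-1}\,\nu^r\|U_\nu\|_E.$$
For $\nu\ge\lambda$ take $e=0$. For $\nu<\lambda$ take $e=N$ and use $\|P_\lambda F\|_{E''}\lesssim\lambda^{-N}\|\nabla^NF\|_{E''}$. ∎

Combining Lemma 4 with (3.1), (3.2) and (2.8), we obtain, for $r\le2$,
$$\begin{aligned}G\in\mathcal O^r_1:&\quad\|G_\lambda\|_X\lesssim\lambda^ra_\lambda,&&\|G_\lambda\|_M\lesssim\varepsilon\lambda^{r-\sigma};\\ G\in\mathcal O^r_2:&\quad\|G_\lambda\|_{X\cap L^2}\lesssim\varepsilon\lambda^ra_\lambda,&&\|G_\lambda\|_{M_2}\lesssim\varepsilon^2\lambda^{r-\sigma};\\ G\in\mathcal O^r_3:&\quad\|G_\lambda\|_Y\lesssim\varepsilon^2\lambda^ra_\lambda.\end{aligned}\tag{3.3}$$
The same bounds hold with $P_\lambda$ replaced by any $\lambda$-multiplier. Summing over $\lambda$ gives $\|G\|_M\lesssim\varepsilon$ in the first case and $\|G\|_{M_2}\lesssim\varepsilon^2$ in the second.

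### The small divisor

Let $b(\xi,\eta)=\int e^{-i(y\cdot\xi+z\cdot\eta)}\,d\mathcal K(y,z)$, where $\mathcal K$ is a finite measure. The bilinear operator with symbol $b$ is
$$B_b(F,v)=\int\tau_yF\,\tau_zv\,d\mathcal K(y,z).$$
For $\mu\le\nu$ define
$$\|b\|_*=\int d|\mathcal K|,\qquad\|b\|_{\mu\nu}=\int\Big(1+\frac\nu\mu|z|\Big)\,d|\mathcal K|.$$
Both norms are submultiplicative. Given labels $j,k,l$, put $c=m_l^2-m_j^2-m_k^2$ and
$$\Omega(\xi,\eta)=\omega_l(\xi+\eta)^2-(\omega_j(\xi)+\omega_k(\eta))^2=c-2\omega_j(\xi)\omega_k(\eta)+2\xi\cdot\eta.$$

**Lemma 5.** *For $\mu\le\nu$ we have $\|\tilde\varphi_\mu(\xi)\tilde\varphi_\nu(\eta)/\Omega\|_{\mu\nu}\lesssim\mu^2/\nu$.*

*Proof.* After replacing $\xi$ by $-\xi$ if $\omega_j\omega_k<0$, we have $\Omega=c\pm2\rho$, where
$$\rho=|\omega_j(\xi)\omega_k(\eta)|-\xi\cdot\eta\ge m_jm_k.$$
By (1.2), $|m_j-m_k|<m_l<m_j+m_k$, which means that $|c|<2m_jm_k$. Thus $|\Omega|\approx\rho$.

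Use polar coordinates $(r,\vartheta)$ for $\xi$ and $(r',\vartheta')$ for $\eta$. On the support of the cutoffs,
$$\rho=\frac{m_j^2m_k^2+m_k^2r^2+m_j^2r'^2}{|\omega_j\omega_k|+rr'}+rr'\big(1-\cos(\vartheta-\vartheta')\big),\tag{3.4}$$
and the first term is comparable to $\nu/\mu$.

If $\mu\le64$, then $\rho\approx\nu$, and all derivatives of $\rho$ formed with $\nabla_\xi$ and $\nu\nabla_\eta$ are $O(\nu)$. The symbol is therefore $\nu^{-1}$ times a normalized bump function at scales $1$ and $\nu$, and the claim follows.

If $\mu>64$, take a smooth partition of the circle into $\mu$ equally spaced arcs of length comparable to $1/\mu$. Use it in both $\vartheta$ and $\vartheta'$. On a pair of sectors that are $e$ steps apart, $\rho\approx(\nu/\mu)\langle e\rangle^2$.

By (3.4), every derivative of $\rho$ formed with $r\partial_r$, $r'\partial_{r'}$, $\mu^{-1}\partial_\vartheta$ and $\mu^{-1}\partial_{\vartheta'}$ is $O(\rho)$. Indeed, this is clear for radial derivatives. One angular derivative gives $O(\nu|\sin(\vartheta-\vartheta')|)=O(\langle e\rangle\nu/\mu)$, and two or more give $O(\nu/\mu)$.

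So the piece of the symbol on this pair of sectors is $(\mu/\nu)\langle e\rangle^{-2}$ times a normalized bump function, adapted to a $\mu\times1$ rectangle in $\xi$ and a $\nu\times(\nu/\mu)$ rectangle in $\eta$. Such a bump function has $\|\cdot\|_{\mu\nu}\lesssim1$. There are $O(\mu)$ pairs for each $e$, and summation proves the lemma. ∎

## 4. A normal form without loss of derivatives

Let
$$\mathcal P_l=\partial_\alpha g^{\alpha\beta}\partial_\beta+m_l^2,\qquad g=g(u,\partial u).$$
We keep the quasilinear principal part in $\mathcal P_l$ and remove only the remaining quadratic terms.

**Lemma 6.** *Let $Z$ be a $\lambda$-multiplier. Then*
$$\|\mathcal P_lZU^l\|_{L^2}\lesssim\varepsilon\lambda a_\lambda.\tag{4.1}$$
*Moreover,*
$$\mathcal P_lZU^l=\sum_{j,k}\ \sum_{\mu\le\nu,\ \nu>\lambda/32}B_Q(U^j_\mu,U^k_\nu)+R,\tag{4.2}$$
*where the symbols $Q=Q^{jk}_{\mu\nu}$ and the remainder $R$ satisfy*
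$$\|Q\|_{\mu\nu}\lesssim\mu\nu(\nu/\lambda)^2,\qquad\|R\|_Y\lesssim\varepsilon^2\lambda a_\lambda.$$

*Proof.* Let $l=(A,\pm)$. Since $\omega_l(D)=\omega_l(D)^{-1}(m_A^2-\operatorname{div}\nabla)$, it suffices to treat $Z\phi$ in place of $ZU^l$, where $\phi$ is $u^A$ or $\partial_\gamma u^A$.

By (1.1) and its first derivatives, $g^{\alpha\beta}\partial_\alpha\partial_\beta\phi+m_l^2\phi=F$ for some $F\in\mathcal O^1_2$. Thus
$$\mathcal P_lZ\phi=ZF+(\partial_\alpha h^{\alpha\beta})Z\partial_\beta\phi+[h^{\alpha\beta},Z]\partial_\alpha\partial_\beta\phi.$$
As $h^{00}=0$, this is a finite sum of terms of the three types
$$ZF,\qquad\tilde G\,ZG,\qquad[H,Z]\partial_xG.\tag{4.3}$$
Here $G,\tilde G\in\mathcal O^1_1$, $H\in\mathcal O^0_1$, and $\partial_x$ is a spatial derivative.

*The $L^2$ bound.* The first two types satisfy (4.1) by (3.1) and (3.3). For the third, the Fourier supports give
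$$[H,Z]\partial_xG=\sum_{\nu>\lambda/32}\Big([H,Z]\partial_xG_\nu-Z(H_\nu\,\partial_xG_{\le\lambda/32})\Big).\tag{4.4}$$
We also have
$$|[H,Z]v|\le\int\!\!\int_0^1|y|\,|\check Z(y)|\,|\tau_{\varsigma y}\nabla H|\,|\tau_yv|\,d\varsigma\,dy.$$
By (2.1), the $L^2$ norm of (4.4) is therefore at most a constant times
$$\sum_{\nu>\lambda/32}\Big(\frac\nu\lambda\|\nabla H\|_M\|G_\nu\|_X+\lambda\|H_\nu\|_X\|G\|_M\Big)\lesssim\varepsilon\lambda a_\lambda.\tag{4.5}$$

*The remainder.* In (4.3), replace $F$ by its quadratic Taylor term and $G,\tilde G,H$ by their linear Taylor terms. Let $R$ be the resulting error. It is a sum of terms (4.3) in which $F$ vanishes to third order, or one of $G,\tilde G,H$ vanishes to second order.

The first two types are $O(\varepsilon^2\lambda a_\lambda)$ in $Y$, directly by (3.1) and (3.3). For the third type, we estimate (4.4) in $Y$. The four norms in (4.5), in order, are replaced by

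* $(M_2,X,L^2,M)$ if $H\in\mathcal O^0_2$;
* $(M,L^2,X,M_2)$ if $G\in\mathcal O^1_2$.

In both cases (3.3) gives the bound $\varepsilon^2\lambda a_\lambda$.

*The quadratic terms.* What remains is a sum of bilinear operators applied to pairs $(U^j,U^k)$. Their symbols have the forms
$$Z(\xi+\eta)b(\xi)b'(\eta),\qquad Z(\eta)b(\xi)b'(\eta),\qquad\big(Z(\eta)-Z(\xi+\eta)\big)b_0(\xi)\,\eta_x\,b'(\eta).$$
Here $b,b'$ have order one, $b_0$ has order zero, and $\eta_x$ is a component of $\eta$. In the last symbol write
$$Z(\eta)-Z(\xi+\eta)=-\int_0^1\xi\cdot\nabla Z(\eta+\varsigma\xi)\,d\varsigma.$$

Decompose both inputs dyadically, and order them so that their frequencies are $\mu\le\nu$. Terms with $\nu\le\lambda/32$ vanish. Insert the cutoffs $\tilde\varphi_\mu(\xi)\tilde\varphi_\nu(\eta)$. Each remaining symbol is a sum or average of products of the following factors:

* an order-one symbol in each variable, which together have $\|\cdot\|_{\mu\nu}\lesssim\mu\nu$;
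* a factor $Z'(\varsigma\xi+\varsigma'\eta)$, with $Z'$ a $\lambda$-multiplier and $\varsigma,\varsigma'\in[0,1]$, whose norm is $\lesssim1+\nu/(\mu\lambda)\lesssim\nu/\lambda$ by (2.1);
* at most one component of $\xi/\lambda$ or $\eta/\lambda$, which contributes $O(\nu/\lambda)$.

This proves the bound for $Q$. ∎

For a fixed label $l$, set
$$L_0=i\omega_l(D),\qquad L_1=\partial_1,\qquad L_2=\partial_2,\qquad L^\alpha=g_0^{\alpha\beta}L_\beta.$$

**Proposition 7.** *Let $w=ZU^l$, where $Z$ is a $\lambda$-multiplier. There is a smooth function $\tilde w$ such that*
$$\|\tilde w-w\|_{X\cap L^2}+\lambda^{-1}\sum_\alpha\|\partial_\alpha\tilde w-L_\alpha w\|_{X\cap L^2}\lesssim\varepsilon a_\lambda,\tag{4.6}$$
$$\|\mathcal P_l\tilde w\|_Y\lesssim\varepsilon^2\lambda a_\lambda.\tag{4.7}$$

*Proof.* First consider a single product. Let $F=\tau_yU^j_\mu$ and $v=\tau_zU^k_\nu$ with $\mu\le\nu$. By (2.2), (3.2) and (3.3),
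$$\|\partial^eF\|_M\lesssim\varepsilon\mu^{e-\sigma},\qquad\|\partial^ev\|_X\lesssim\nu^ea_\nu\tag{4.8}$$
for derivatives of order $e\le2$ that contain at most one $\partial_t$. The Leibniz rule gives
$$\mathcal P_l(Fv)=F\,\mathcal P_kv+v\,\mathcal P_jF+2h^{\alpha\beta}\partial_\alpha F\partial_\beta v+\big(2g_0^{\alpha\beta}\partial_\alpha F\partial_\beta v+cFv\big).$$
We treat the four terms in turn.

1. We have $\mathcal P_kv=\tau_z\mathcal P_kU^k_\nu+\partial_\alpha\big((h-\tau_zh)^{\alpha\beta}\partial_\beta v\big)$. Also $\|h-\tau_zh\|_M\lesssim\varepsilon|z|$ and $\|\partial h\|_M\lesssim\varepsilon$. By (4.1), (4.8) and $h^{00}=0$,
$$\|F\,\mathcal P_kv\|_Y\le\|F\|_M\|\mathcal P_kv\|_{L^2}\lesssim\varepsilon^2\mu^{-\sigma}(1+\nu|z|)\,\nu a_\nu.$$

2. We have $\mathcal P_jF=\tau_y(\partial_t+i\omega_j(D))\mathcal N^j_\mu+\partial_\alpha(h^{\alpha\beta}\partial_\beta F)$, and $\partial_t\mathcal N\in\mathcal O^2_2$. Hence
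$$\|v\,\mathcal P_jF\|_Y\le\|\mathcal P_jF\|_{M_2}\|v\|_X\lesssim\varepsilon^2\mu^{2-\sigma}a_\nu.$$

3. By (3.1) and (4.8), $\|h\,\partial F\,\partial v\|_Y\lesssim\varepsilon^2\mu^{1-\sigma}\nu a_\nu$.

4. In the last term replace $\partial_tF$ by $i\omega_j(D)F$ and $\partial_tv$ by $i\omega_k(D)v$. The result is the bilinear operator $B_\Omega(F,v)$ with symbol $\Omega$. The error is
$$2\,\tau_y\mathcal N^j_\mu\,\partial_tv+2i\,\omega_j(D)F\;\tau_z\mathcal N^k_\nu.$$
Estimating the first product in $M_2\times X$ and the second in $M\times L^2$, we find that its $Y$ norm is $O(\varepsilon^2\mu^{1-\sigma}\nu a_\nu)$.

Altogether,
$$\|\mathcal P_l(Fv)-B_\Omega(F,v)\|_Y\lesssim\varepsilon^2\mu^{1-\sigma}\Big(1+\frac\nu\mu|z|\Big)\nu a_\nu.\tag{4.9}$$
By (4.8) we also have
$$\|Fv\|_{X\cap L^2}+\nu^{-1}\|\partial(Fv)\|_{X\cap L^2}\lesssim\varepsilon\mu^{-\sigma}a_\nu.\tag{4.10}$$

Now, for each term of (4.2), put $b=Q\,\tilde\varphi_\mu(\xi)\tilde\varphi_\nu(\eta)/\Omega$. Lemma 5 gives $\|b\|_{\mu\nu}\lesssim\mu^3(\nu/\lambda)^2$. Define
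$$\tilde w=w-\sum_{j,k}\ \sum_{\mu\le\nu,\ \nu>\lambda/32}B_b(U^j_\mu,U^k_\nu).$$
Integrate (4.9) against the kernel of $b$. The terms $B_{b\Omega}$ cancel the quadratic terms in (4.2). Since $\sigma>4$,
$$\|\mathcal P_l\tilde w\|_Y\lesssim\|R\|_Y+\varepsilon^2\sum_\mu\mu^{4-\sigma}\sum_{\nu>\lambda/32}(\nu/\lambda)^2\nu a_\nu\lesssim\varepsilon^2\lambda a_\lambda.$$
Summing (4.10) in the same way bounds $\tilde w-w$ and $\lambda^{-1}\partial(\tilde w-w)$ by $O(\varepsilon a_\lambda)$ in $X\cap L^2$. Finally, $\partial_tw-L_0w=Z\mathcal N^l$ is $O(\varepsilon\lambda a_\lambda)$ in $X\cap L^2$ by (3.3). This proves (4.6). ∎

## 5. The energy estimate and a cone estimate

Fix $l$ and $\lambda$. Put $w=U^l_\lambda$ and $w^\gamma=\lambda^{-1}L^\gamma w$ for $\gamma=0,1,2$. Proposition 7 applies to these four functions and gives $\tilde w$ and $\tilde w^\gamma$. Define modified energy and momentum currents by
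$$J^{\alpha\gamma}=\lambda^{-1}\operatorname{Re}\,g^{\alpha\beta}\Big(\partial_\beta\tilde w\;\overline{\tilde w^\gamma}-\tilde w\;\overline{\partial_\beta\tilde w^\gamma}\Big).$$
Since $g$ is real and symmetric,
$$\partial_\alpha J^{\alpha\gamma}=\lambda^{-1}\operatorname{Re}\Big(\mathcal P_l\tilde w\;\overline{\tilde w^\gamma}-\tilde w\;\overline{\mathcal P_l\tilde w^\gamma}\Big).$$
Both $\tilde w$ and $\tilde w^\gamma$ are $O(a_\lambda)$ in $X$. So (4.7) and the definition of $Y$ give
$$\|\partial_\alpha J^{\alpha\gamma}\|_{L^1_{t,x}}\lesssim\varepsilon^2a_\lambda^2.\tag{5.1}$$
By (4.6) and $\|h\|_M\lesssim\varepsilon$,
$$J^{\alpha\gamma}=\lambda^{-2}\operatorname{Re}\big(L^\alpha w\,\overline{L^\gamma w}-w\,\overline{L^\alpha L^\gamma w}\big)+\mathcal E^{\alpha\gamma},\qquad\|\mathcal E\|_{L^\infty L^1\cap L^2L^1}\lesssim\varepsilon a_\lambda^2.\tag{5.2}$$

In particular, $\int J^{00}dx=2\lambda^{-2}\|\omega_l(D)w\|_2^2+O(\varepsilon a_\lambda^2)$. Together with (5.1) and $\varepsilon\le\theta^2$, this gives
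$$\|U_\lambda\|_{L^\infty L^2}\lesssim\theta a_\lambda.\tag{5.3}$$
This is the required improvement of (B1).

The same currents show that high frequencies leave every cone strictly inside the light cone.

**Proposition 8.** *There is $C_1$ such that, if $0<\delta\le1/4$ and $\delta\lambda^2\ge C_1$, then for all $(t_0,x_0)$,*
$$\int_0^T\!\!\int_{|x-x_0|\le(1-2\delta)|t-t_0|}\frac{|U_\lambda|^2}{\langle t-t_0\rangle}\,dx\,dt\lesssim\delta^{-1}\log(1/\delta)\,a_\lambda^2.$$

*Proof.* Translate the coordinates so that $(t_0,x_0)=0$. By (B1), the times $|t|\le\delta^{-2}$ contribute $O(\log(1/\delta)a_\lambda^2)$. The remaining times form at most two intervals. Let $I$ be one of them.

*Step 1: a convex weight.* Fix a smooth $\kappa:\mathbb R\to[0,1]$ with $\kappa=0$ on $(-\infty,1/2]$ and $\kappa=1$ on $[1,\infty)$. Define the smooth even function $\Gamma$ by
$$\Gamma(0)=\Gamma'(0)=0,\qquad\Gamma''(r)=\frac{\kappa((1-r^2)/\delta)}{1-r^2}.$$
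Put $r=|x|/|t|$ and $\psi(t,x)=|t|\,\Gamma(r)$.

The function $\Gamma$ is independent of $\delta$ for $r\le1/2$ and is affine for $r\ge1$. Also $|\Gamma'|+|\Gamma-r\Gamma'|\lesssim\log(1/\delta)$. Consequently
$$|\partial\psi|\lesssim\log(1/\delta),\qquad|\partial^2\psi|\lesssim\delta^{-1}|t|^{-1},\qquad|\nabla\partial^2\psi|\lesssim\delta^{-2}t^{-2}.\tag{5.4}$$

Write $\psi_{\alpha\gamma}=\partial_\alpha\partial_\gamma\psi$. For $\zeta=(\zeta^0,\zeta')\in\mathbb C^{1+2}$, let $\zeta_\parallel$ and $\zeta_\perp$ be the components of $\zeta'$ along and perpendicular to $x/t$. Direct differentiation gives
$$|t|\,\psi_{\alpha\gamma}\zeta^\alpha\overline{\zeta^\gamma}=\Gamma''(r)\,|\zeta_\parallel-r\zeta^0|^2+\frac{\Gamma'(r)}r|\zeta_\perp|^2\ge0.$$
For $r\le1-\delta$ we have $\Gamma''\ge\frac1{2(1-r)}$ and $\Gamma'/r\ge1$. By convexity of $|\cdot|^2$,
$$|\zeta_\parallel|^2\le r|\zeta^0|^2+\frac{|\zeta_\parallel-r\zeta^0|^2}{1-r}.$$

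Choose a cutoff $0\le\chi\le1$ that equals $1$ for $r\le1-2\delta$, vanishes for $r\ge1-\delta$, and satisfies $|\nabla\chi|\lesssim(\delta|t|)^{-1}$. The inequalities above show that, everywhere,
$$2|t|\,\psi_{\alpha\gamma}\zeta^\alpha\overline{\zeta^\gamma}\ge\chi^2\big(|\zeta'|^2-(1-\delta)|\zeta^0|^2\big).\tag{5.5}$$

*Step 2: the Morawetz identity.* We have
$$\frac d{dt}\int J^{0\gamma}\partial_\gamma\psi\,dx=\int J^{\alpha\gamma}\psi_{\alpha\gamma}\,dx+\int\partial_\alpha J^{\alpha\gamma}\,\partial_\gamma\psi\,dx.$$
By (5.1), (5.2) and (5.4), it follows that
$$\Big|\int_I\!\int J^{\alpha\gamma}\psi_{\alpha\gamma}\,dx\,dt\Big|\lesssim\log(1/\delta)\,a_\lambda^2.$$
Insert (5.2). The contribution of $\mathcal E$ is $\lesssim\delta^{-1}\|t^{-1}\|_{L^2(I)}\,\varepsilon a_\lambda^2\lesssim\varepsilon a_\lambda^2$.

The operators $L^\alpha\tilde P_\lambda$ are skew-adjoint. By (2.1), for any Lipschitz function $\phi$,
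$$\|[L^\alpha\tilde P_\lambda,\phi]\|_{L^2_x\to L^2_x}\lesssim\|\nabla\phi\|_\infty.\tag{5.6}$$
Hence, at each time,
$$-\int\psi_{\alpha\gamma}\,w\,\overline{L^\alpha L^\gamma w}\,dx=\int\psi_{\alpha\gamma}L^\alpha w\,\overline{L^\gamma w}\,dx+O(\lambda\delta^{-2}t^{-2}a_\lambda^2).$$
Since $\int_I\delta^{-2}t^{-2}dt\le1$, applying (5.5) with $\zeta^\alpha=L^\alpha w$ yields
$$\int_I\frac{\|\chi\nabla w\|_2^2-(1-\delta)\|\chi L_0w\|_2^2}{\lambda^2|t|}\,dt\le C\log(1/\delta)\,a_\lambda^2.\tag{5.7}$$

*Step 3: coercivity.* From $-L_0^2=m_l^2-\Delta$ and (5.6),
$$\|\chi L_0w\|_2^2=\|\chi\nabla w\|_2^2+m_l^2\|\chi w\|_2^2+O(\lambda\|\nabla\chi\|_\infty a_\lambda^2).$$
Also $\lambda w=ZL_0w$ for the $\lambda$-multiplier $Z=\lambda L_0^{-1}\tilde P_\lambda$. Commuting $\chi$ with $Z$ gives
$$\lambda\|\chi w\|_2\lesssim\|\chi L_0w\|_2+\|\nabla\chi\|_\infty a_\lambda.$$
So, for some $c_1>0$, the numerator in (5.7) is at least
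$$(c_1\delta\lambda^2-m_l^2)\|\chi w\|_2^2-C\lambda(\delta|t|)^{-1}a_\lambda^2.$$
The last term contributes $O(a_\lambda^2)$ to (5.7). If $C_1$ is large, we conclude that
$$\delta\int_I|t|^{-1}\|\chi w\|_2^2\,dt\lesssim\log(1/\delta)\,a_\lambda^2.$$
Summing over $l$ finishes the proof. ∎

## 6. The bilinear estimate against a free wave

**Proposition 9.** *There is $C_2$ such that, for $\lambda\ge C_2\mu$, every label $j$ and every $\phi\in L^2(\mathbb R^2)$,*
$$\big\||U_\lambda|\;e^{it\omega_j(D)}\tilde P_\mu\phi\big\|_{L^2}\lesssim\mu^2\log^{1/2}(2\mu)\;a_\lambda\|\phi\|_2.$$

*Proof.* Let $d\mathfrak n=|U_\lambda|^2dx\,dt$ on $[0,T]\times\mathbb R^2$. Regard $\mathcal T\phi=e^{it\omega_j(D)}\tilde P_\mu\phi$ as an operator from $L^2(\mathbb R^2)$ to $L^2(d\mathfrak n)$. Then $\mathcal T\mathcal T^*$ has the Hermitian kernel $K_\mu(t-t_0,x-x_0)$ with respect to $\mathfrak n$. Schur's test gives
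$$\|\mathcal T\|^2\le\sup_{t_0,x_0}\int|K_\mu(t-t_0,x-x_0)|\,d\mathfrak n(t,x).\tag{6.1}$$

Choose $\delta=c_2\mu^{-2}$, with $c_2\le1/4$ so small that $|\nabla\omega_j|\le1-3\delta$ on $|\xi|\le4\mu$. If $C_2$ is large, then $\delta\lambda^2\ge C_1$. By (2.4) and Proposition 8, the region $|x-x_0|\le(1-2\delta)|t-t_0|$ contributes at most
$$C\mu^2\delta^{-1}\log(1/\delta)\,a_\lambda^2\lesssim\mu^4\log(2\mu)\,a_\lambda^2$$
to (6.1).

Now suppose that $|x|>(1-2\delta)|t|$. The $\xi$-derivative of the phase $x\cdot\xi+t\omega_j(\xi)$ in the direction $x/|x|$ is at least $\delta|t|$, and its higher derivatives are $O(|t|)$. Two integrations by parts in this direction, together with (2.4), give
$$|K_\mu(t,x)|\lesssim\mu^2\min\big(\langle t\rangle^{-1},\ \delta^{-4}t^{-2}\big).$$
The time integral of the right side is $O(\mu^2\log(2\mu))$. By (B1), the remaining region therefore contributes $O(\mu^2\log(2\mu)a_\lambda^2)$ to (6.1). ∎

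## 7. Completion of the bootstrap

To improve (B2) and (B3), we compare $U$ with free waves. For this we use the classical normal form, whose loss of derivatives is now affordable.

### The classical normal form

Fix $l$. The quadratic Taylor term of $\mathcal N^l$ is a sum of products of a component of $\mathbf u^{(0)}$ and a component of $\mathbf u^{(1)}$. Hence
$$\mathcal N^l=\sum_{j,k}\sum_{\mu\le\nu}B_{Q}(U^j_\mu,U^k_\nu)+\mathcal R,$$
with $\mathcal R\in\mathcal O^1_3$ and new symbols $Q$ satisfying $\|Q\|_*\lesssim\nu$.

Let $\Phi=\omega_j(\xi)+\omega_k(\eta)-\omega_l(\xi+\eta)$. Then
$$\Phi^{-1}=-\big(\omega_j(\xi)+\omega_k(\eta)+\omega_l(\xi+\eta)\big)\,\Omega^{-1}.$$
The kernel of $\omega_l(D)P_{\le8\nu}$ has $L^1$ norm $O(\nu)$, and likewise for $\omega_j$ and $\omega_k$. By Lemma 5, the symbol $b=Q\,\tilde\varphi_\mu(\xi)\tilde\varphi_\nu(\eta)/(i\Phi)$ therefore satisfies $\|b\|_*\lesssim\mu^2\nu$.

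Put $\mathcal B=\sum_{j,k}\sum_{\mu\le\nu}B_b(U^j_\mu,U^k_\nu)$. By (2.2),
$$(\partial_t-i\omega_l(D))(U^l-\mathcal B)=\mathcal C,\tag{7.1}$$
where
$$\mathcal C=\mathcal R-\sum_{j,k}\sum_{\mu\le\nu}\Big(B_b(\mathcal N^j_\mu,U^k_\nu)+B_b(U^j_\mu,\mathcal N^k_\nu)\Big).$$
In these sums, only terms with $\nu\gtrsim\lambda$ contribute to $\mathcal B_\lambda$ and $\mathcal C_\lambda$.

**Lemma 10.** *Let $\Theta(t)=\sum_\mu\mu^2\|U_\mu(t)\|_\infty$. Then*
$$\|\Theta\|_{L^p}\lesssim\varepsilon,\qquad\|\mathcal B_\lambda(t)\|_2+\|\mathcal N_\lambda(t)\|_2\lesssim\lambda\Theta(t)\,a_\lambda,\tag{7.2}$$
$$\|\mathcal C_\lambda\|_{L^1L^2}\lesssim\varepsilon^2\lambda^{2p-2}a_\lambda,\tag{7.3}$$
$$\|\mathcal B_\lambda\|_{L^pL^q}+\|\mathcal B_\lambda\|_{L^2L^\infty}\lesssim\varepsilon\lambda^2a_\lambda.\tag{7.4}$$

*Proof.* By (B2) and Bernstein's inequality, $\|\Theta\|_{L^p}\lesssim\sum_\mu\mu^5a_\mu\lesssim\varepsilon$. The fixed-time bound for $\mathcal B_\lambda$ follows by placing the two inputs in $L^\infty_x\times L^2_x$. The bound for $\mathcal N_\lambda$ is Lemma 4 at a fixed time. This proves (7.2).

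For (7.3), let $S=L^pL^q$ and $S_*=L^{p_*}L^{q_*}$, where $1/p_*=1-2/p$ and $1/q_*=1/2-2/q$. Hölder's inequality gives
$$S\cdot S\subset L^{p/2}L^{q/2},\qquad S\cdot S_*\subset L^{p'}L^p,\qquad S\cdot S\cdot S_*\subset L^1L^2.$$
By interpolation,
$$\|U_\nu\|_{S_*}\le\|U_\nu\|_{L^\infty L^2}^{3-p}\|U_\nu\|_S^{p-2}\le\nu^{2p-4}a_\nu.$$
Also $\|\mathbf u^{(1)}\|_S\lesssim\varepsilon$. Lemma 4 now gives
$$\|\mathcal R_\lambda\|_{L^1L^2}\lesssim\varepsilon^2\lambda^{2p-3}a_\lambda,\qquad\|\mathcal N_\mu\|_{L^{p/2}L^{q/2}}\lesssim\varepsilon\mu^3a_\mu,\qquad\|\mathcal N_\nu\|_{L^{p'}L^p}\lesssim\varepsilon\nu^{2p-3}a_\nu.$$
The bilinear terms in $\mathcal C_\lambda$ are thus bounded in $L^1L^2$ by a constant times
$$\sum_{\mu\le\nu,\ \nu\gtrsim\lambda}\mu^2\nu\Big(\varepsilon\mu^3a_\mu\cdot\nu^{2p-4}a_\nu+\mu^2a_\mu\cdot\varepsilon\nu^{2p-3}a_\nu\Big)\lesssim\varepsilon^2\lambda^{2p-2}a_\lambda.$$

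For (7.4), placing the inputs in $S\times L^\infty_{t,x}$ gives
$$\|\mathcal B_\lambda\|_S\lesssim\sum_{\mu\le\nu,\ \nu\gtrsim\lambda}\mu^2\nu\cdot\mu^2a_\mu\cdot\nu a_\nu\lesssim\varepsilon\lambda^2a_\lambda.$$
Finally, (B3) gives $\|\mathcal B_\lambda\|_{L^2}\lesssim\varepsilon\lambda a_\lambda$, and Bernstein's inequality then gives the $L^2L^\infty$ bound. ∎

### Subdivision of time

**Lemma 11.** *For each $l$ and $\mu$, the interval $[0,T]$ can be divided into $O(\mu^{2p-2})$ intervals $I$ with the following property. On each $I$, one of the two functions $W=U^l_\mu$ and $W=U^l_\mu-\mathcal B_\mu$ satisfies, for some $t_I\in I$,*
$$\|W(t_I)\|_2+\|(\partial_t-i\omega_l(D))W\|_{L^1(I;L^2)}\lesssim\theta a_\mu.\tag{7.5}$$

*Proof.* By (7.2), (7.3) and $p\le2p-2$, there is a partition into $O(\mu^{2p-2})$ intervals on which
$$\|\mathcal C_\mu\|_{L^1(I;L^2)}\le\varepsilon a_\mu,\qquad\int_I(\mu\Theta/\varepsilon)^p\,dt\le1.$$

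If $\mu\Theta(t_I)\le\varepsilon$ for some $t_I\in I$, take $W=U^l_\mu-\mathcal B_\mu$. Then (7.5) follows from (5.3), (7.1) and (7.2).

Otherwise $\mu\Theta/\varepsilon>1$ throughout $I$, so $\int_I\mu\Theta\,dt\le\varepsilon$. Take $W=U^l_\mu$. Then (7.5) follows from (5.3), (2.2) and (7.2). ∎

By Duhamel's formula and Minkowski's inequality, (2.5) and Proposition 9 apply to $W$ on $I$, with $\|\phi\|_2$ replaced by the left side of (7.5). They also apply to every translate $\tau_yW$.

### Improvement of (B2)

Sum the $p$-th powers over the intervals and use (7.4). This gives
$$\|U_\mu\|_{L^pL^q}\lesssim\mu^{(2p-2)/p}\mu^{2/p}\,\theta a_\mu+\varepsilon\mu^2a_\mu\lesssim\theta\mu^2a_\mu.\tag{7.6}$$

### Improvement of (B3)

Suppose first that $\lambda\ge C_2\mu$. Apply Proposition 9 on each interval and sum the squares. Estimate the contribution of $\mathcal B_\mu$ by (B1) and the $L^2L^\infty$ bound in (7.4). Since $\sigma+p+1<s$,
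$$\big\||U_\lambda|\,|\tau_yU_\mu|\big\|_{L^2}\lesssim\Big(\mu^{p-1}\mu^2\log^{1/2}(2\mu)\,\theta a_\mu+\varepsilon\mu^2a_\mu\Big)a_\lambda\lesssim\theta\varepsilon\mu^{-\sigma}a_\lambda.$$

Suppose next that $\lambda<C_2\mu$. Interpolating (5.3) with (7.6) gives $\|U_\nu\|_{L^4_{t,x}}\lesssim\theta\nu^{p/2}a_\nu$. Hence
$$\big\||U_\lambda|\,|\tau_yU_\mu|\big\|_{L^2}\lesssim\theta^2\mu^pa_\mu a_\lambda\lesssim\theta\varepsilon\mu^{-\sigma}a_\lambda.$$

Together with (5.3) and (7.6), this proves Proposition 3. ∎

## 8. Proofs of the main results

### Proof of Theorem 1

Time reversal preserves the class (1.1), so it suffices to consider $t\ge0$. We may assume that the data are nonzero. Fix $\theta<1$ small enough for Proposition 3 and such that $C_0\theta\le1/2$. Define
$$c_\lambda=\sum_\nu\min(\nu/\lambda,\lambda/\nu)\,\nu^s\|U_\nu(0)\|_2,\qquad a_\lambda=\theta^{-1}\lambda^{-s}c_\lambda,\qquad\varepsilon=\theta^{-1}\|(c_\lambda)\|_{\ell^2}.$$
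Then $\|(c_\lambda)\|_{\ell^2}\approx\|u[0]\|_{\mathcal H^s}$, condition (2.7) holds, and $\|U_\lambda(0)\|_2\le\theta a_\lambda$. If $\varepsilon_0$ is small, then $\varepsilon\le\theta^2$.

*Smooth approximations.* For dyadic $R$, let $u_{(R)}$ be the smooth solution with data $P_{\le R}u[0]$. These data satisfy the same dyadic bounds.

Let $\mathcal Q(T)$ be the supremum of the ratios of the left sides to the right sides in (B1)–(B3), for $u_{(R)}$ on $[0,T]$. On compact time intervals, the dyadic pieces of a smooth solution decay faster than any power of the frequency, whereas $a_\lambda\ge a_1\lambda^{-s-1}$. So $\mathcal Q$ is finite and continuous, and $\mathcal Q(0)\le\theta$.

By Proposition 3, $\mathcal Q\le1$ implies $\mathcal Q\le1/2$. Hence (B1)–(B3) hold throughout the lifespan. In particular the $\mathcal H^s$ norm remains $O(\varepsilon)$, and $u_{(R)}$ is global.

*Passage to the limit.* By (2.3), $u_{(R)}[t]$ converges in $\mathcal H^0$, locally uniformly in $t$. By (B1) and $\sum_\lambda\lambda^{2s}a_\lambda^2=\varepsilon^2$, the high-frequency tails are uniformly small in $\mathcal H^s$. Thus the convergence also holds in $\mathcal H^s$.

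The limit $u$ is a global solution, continuous in $\mathcal H^s$, and it satisfies (B1)–(B3) on $[0,\infty)$. This gives the uniform bound. Uniqueness follows from (2.3).

*Scattering.* The identity (7.1) and the estimates (7.2), (7.3) use only the equation, (B1) and (B2). They therefore hold for $u$ on $[0,\infty)$. By (7.1) and (7.3), for each $\lambda$ the function
$$e^{-it\omega_l(D)}(U^l_\lambda-\mathcal B_\lambda)(t)$$
converges in $L^2_x$ as $t\to\infty$.

The function $\Theta$ is Lipschitz, because $\|\partial_tU_\mu\|_\infty\lesssim\mu^2a_\mu$. It also belongs to $L^p(0,\infty)$, so $\Theta(t)\to0$. By (7.2), $\|\mathcal B_\lambda(t)\|_2\to0$.

Thus every dyadic piece of $e^{-it\omega_l(D)}U^l(t)$ converges in $L^2_x$. By (B1) and dominated convergence in $\lambda$, the whole function converges in $H^s$. This is the asserted scattering in $\mathcal H^s$. ∎

### Proof of Corollary 2

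(a) Put $\phi=(u,\partial u)$ and $g^{\alpha\beta}=g_0^{\alpha\beta}-F^{\alpha\beta}$, where $F^{\alpha\beta}$ is the symmetrized derivative of $F$ with respect to $\partial_\alpha\partial_\beta u$. The equation and its first derivatives read
$$(g^{\alpha\beta}\partial_\alpha\partial_\beta+1)u=F-F^{\alpha\beta}\partial_\alpha(\partial_\beta u),$$
$$(g^{\alpha\beta}\partial_\alpha\partial_\beta+1)\partial_\gamma u=F_u\,\partial_\gamma u+F_{\partial_\alpha u}\,\partial_\alpha(\partial_\gamma u).$$
This is a system of the form (1.1) for $\phi$, and $\|\phi[0]\|_{\mathcal H^{s-1}}\approx\|u[0]\|_{\mathcal H^s}$. Apply Theorem 1 to it with $s-1>7$.

For smooth data, uniqueness shows that the resulting global solution equals $(u,\partial u)$, where $u$ is the local solution of the fully nonlinear equation. Hence $u$ stays small and is global.

For general data, approximate by smooth data. By (2.3) and interpolation with the uniform bounds, both the relation $\phi=(u,\partial u)$ and the equation pass to the limit. Continuity, boundedness and scattering of $u$ and $\nabla u$ in $\mathcal H^{s-1}$ give the same properties for $u$ in $\mathcal H^s$. Uniqueness follows from uniqueness for the system.

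(b) By approximation, it suffices to consider smooth data. Join $u[0]$ to $u'[0]$ by a line segment. Let $v$ be the solution whose data lie at a point of this segment, and let $\dot v$ be its derivative along the segment. Writing $\mathbf v=(v,\partial v)$, we have
$$g^{\alpha\beta}(\mathbf v)\partial_\alpha\partial_\beta\dot v^A+m_A^2\dot v^A=Df^A(\mathbf v)\dot{\mathbf v}-\big(Dg^{\alpha\beta}(\mathbf v)\dot{\mathbf v}\big)\,\partial_\alpha(\partial_\beta v^A).$$
Each $\partial_\gamma v$ solves the same linear equation. So for every real $\kappa$, the function $(v,\partial v,\kappa\dot v)$ solves one fixed system of the form (1.1), with the same set of masses.

Choose $\kappa$ so that $\|\kappa\dot v[0]\|_{\mathcal H^{s-1}}$ equals a fixed small constant. Theorem 1, applied with $s-1$, gives
$$\sup_t\|\dot v[t]\|_{\mathcal H^{s-1}}\lesssim\|\dot v[0]\|_{\mathcal H^{s-1}}.$$
Integrating along the segment proves the upper bound. Applying the upper bound with initial time $t$ proves the lower bound.

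If two small solutions have the same scattering state, their difference tends to zero in $\mathcal H^{s-1}$. The lower bound then shows that they coincide. ∎

## References

1. J.-M. Delort, D. Fang, *Almost global existence for solutions of semilinear Klein–Gordon equations with small weakly decaying Cauchy data*, Comm. Partial Differential Equations 25 (2000).
2. G. M. Graf, *Asymptotic completeness for N-body short-range quantum systems: a new proof*, Comm. Math. Phys. 132 (1990).
3. L. Hörmander, *Lectures on Nonlinear Hyperbolic Differential Equations*, Springer, 1997.
4. F. Hou, H. Yin, *Long time solutions of quasilinear Klein–Gordon equations with small weakly decaying initial data*, arXiv:2302.10384.
5. H. Huang, M. Ifrim, D. Tataru, *Enhanced lifespan bounds for 1D quasilinear Klein–Gordon flows*, arXiv:2602.08055.
6. J. K. Hunter, M. Ifrim, D. Tataru, T. K. Wong, *Long time solutions for a Burgers–Hilbert equation via a modified energy method*, Proc. Amer. Math. Soc. 143 (2015).
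7. M. Ifrim, B. Pineau, D. Tataru, *Rough global solutions for 3D gravity waves with nonlocalized data*, arXiv:2611.36584.
8. M. Ifrim, D. Tataru, *Global solutions for cubic quasilinear Schrödinger flows in two and higher dimensions*, arXiv preprint, 2024.
9. T. Kato, *The Cauchy problem for quasi-linear symmetric hyperbolic systems*, Arch. Rational Mech. Anal. 58 (1975).
10. M. Keel, T. Tao, *Small data blow-up for semilinear Klein–Gordon equations*, Amer. J. Math. 121 (1999).
11. K. Nakanishi, *Energy scattering for nonlinear Klein–Gordon and Schrödinger equations in spatial dimensions 1 and 2*, J. Funct. Anal. 169 (1999).
12. K. Nakanishi, W. Schlag, *Invariant Manifolds and Dispersive Hamiltonian Evolution Equations*, EMS, 2011.
13. T. Ozawa, K. Tsutaya, Y. Tsutsumi, *Global existence and asymptotic behavior of solutions for the Klein–Gordon equations with quadratic nonlinearity in two space dimensions*, Math. Z. 222 (1996); and *Remarks on the Klein–Gordon equation with quadratic nonlinearity in two space dimensions*, in Nonlinear Waves, 1997.
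14. T. Schottdorf, *Global existence without decay for quadratic Klein–Gordon equations*, arXiv:1209.1518.
15. J. Shatah, *Normal forms and quadratic nonlinear Klein–Gordon equations*, Comm. Pure Appl. Math. 38 (1985).
16. J. C. H. Simon, E. Taflin, *The Cauchy problem for nonlinear Klein–Gordon equations*, Comm. Math. Phys. 152 (1993).
17. T. Tao, *Global regularity of wave maps II. Small energy in two dimensions*, Comm. Math. Phys. 224 (2001).
18. W. Xu, Y. Zhou, *Global existence of classical solutions to 3D nonlinear Klein–Gordon equations with low-regularity initial data*, arXiv:2608.29250.
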